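# Uniqueness in law for stochastic wave, heat and Volterra equations with elliptic Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove weak existence and uniqueness for a general class of systems driven by white noise whose diffusion coefficient is uniformly elliptic and Hölder continuous of any positive order. The class includes the stochastic wave equation, fractional heat equations and stochastic Volterra equations. For systems of heat equations, and for Volterra equations with monotone kernel, Dini continuity suffices. The proof combines Cameron–Martin shifts that steer finitely many observables with a parametrix expansion in which the number of observables grows.

## 1. Introduction

A finite-dimensional diffusion with bounded, continuous, uniformly elliptic covariance is unique in law [SV]. We study the corresponding question for

$$\partial_t^2u=\partial_x^2u+\sigma(u)\dot W,\qquad \partial_tu=\partial_x^2u+\sigma(u)\dot W,\qquad u_t=g_t+\int_0^tK(t-r)\sigma(u_r)\,dW_r,$$

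where $\dot W$ is white noise and $\sigma$ is elliptic and $\beta$-Hölder.

### Previous results

* **Wave equation.** Han [H2] proved uniqueness in law on an interval for $\beta>3/4$.
* **Volterra equations.** Let $K(t)=t^{H-1/2}$ with $H\le 1/2$. Mytnik–Salisbury [MS] and Prömel–Scheffels [PS] proved pathwise uniqueness in dimension one for $\beta>1/(2H+1)$. Hamaguchi [Ha] proved uniqueness in law for elliptic systems with completely monotone kernels under a "balance condition", which gives the same threshold for this kernel. He raised the question of whether that condition can be dropped.
* **Heat equation.** Without ellipticity, pathwise uniqueness holds for $\beta>3/4$ [MP] and $\beta=3/4$ [LXY], and uniqueness in law can fail for $\beta<3/4$ [MMP]. With ellipticity, Han treated $\beta>3/4$ [H1], then systems on the circle with $\beta>2/3$ [H3], and recently the scalar equation on the circle with any $\beta>0$ [H4]. The vector case for all $\beta>0$ is left open in [H4, Candidate generalization 1.3]. Boundary conditions, fractional Laplacians, the real line and the wave equation are listed as open directions in [H4, Remark 1.4] and [H3, §1.2].

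### New results

**Theorem A.** Let $u$ take values in $\mathbb R^m$. Let $\sigma(t,x,y)$ be a bounded Borel $m\times m$ matrix with $\sigma\sigma^T\ge\lambda I$, $\lambda>0$. Consider mild solutions with deterministic initial data.

1. Suppose $\sigma$ is $\beta$-Hölder in $y$, uniformly in $(t,x)$, for **some $\beta>0$**. Then weak existence and uniqueness in law hold for:
   * the wave equation on $\mathbb R$, on the circle, or on $(0,1)$ with Dirichlet or Neumann conditions;
   * the equation $\partial_tu=-(-\Delta)^\alpha u+\sigma\dot W$ on $\mathbb R^d$, with $2\alpha>d$;
   * Volterra systems with kernel $\operatorname{diag}(t^{H_i-1/2})$, for arbitrary $H_i>0$.
2. Suppose only that $\sigma$ is **Dini continuous** in $y$, uniformly in $(t,x)$. Then the same conclusion holds for:
   * the heat equation on $\mathbb R$, on the circle, or on $(0,1)$ with Dirichlet or Neumann conditions;
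   * Volterra systems with any scalar kernel $K\in L^2(0,T)\setminus\{0\}$ that is nonnegative and nonincreasing.

For elliptic coefficients this removes the Hölder thresholds for the wave and Volterra equations, as well as the balance condition. It settles the vector case of the heat equation, and it improves the scalar theorem of [H4] from Hölder to Dini. No regularity in $(t,x)$ is needed. Theorem A follows from Theorem B below, which also covers measurable drifts and unbounded $\sigma$.

### Method

Our use of noise shifts resembles the device at the centre of Odasso's work on the Ginzburg–Landau equation [O] and of the coupling literature on which it builds. One does not try to control the whole infinite-dimensional state. One steers finitely many observables by a shift of the noise and estimates the Girsanov cost. In [O] the observables are the low modes, and the noise coefficient is assumed to depend only on them.

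No fixed finite family of observables determines a pointwise coefficient $\sigma(u(t,x))$. We therefore freeze $\sigma$ at the linear prediction of $u$ from finitely many point values, and correct the error by adding one more point. The shift enters in infinitesimal form, as a Gaussian integration by parts.

Freezing at the target variables comes from Levi's parametrix, as used by Bass and Perkins [BP]. An expansion that adds observation points also occurs in [H4], to finite depth and inside a coupling argument. Here we sum the entire series. The main new estimate is Proposition 4, which sums the costs by comparison with the density of a point process.

## 2. The general theorem

Let $(S,dx)$ be a $\sigma$-finite standard Borel measure space. For Volterra equations it is a single point. Put $Z=(0,T]\times S$, with measure $dw=dt\,dx$, and write $t(w)$ for the time coordinate of $w$. We write $|\cdot|$ for Euclidean and Frobenius norms and $\|\cdot\|$ for Hilbert space norms.

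Let $G:Z\times Z\to\mathbb R^{p\times m}$ be Borel, with $G_z:=G(z,\cdot)\in L^2(Z)$ and $G(z,w)=0$ unless $t(w)<t(z)$. Let $g,b,\sigma$ be Borel, with values in $\mathbb R^p$, $\mathbb R^m$ and $\mathbb R^{m\times m}$. Consider

$$u(z)=g(z)+\int_Z G(z,w)\big[b(w,u(w))\,dw+\sigma(w,u(w))\,W(dw)\big].\tag{1}$$

A *solution* consists of an $\mathbb R^m$-valued white noise $W$ relative to some filtration and a progressively measurable field $u$ such that $\int_Z|b(w,u(w))|^2dw<\infty$ a.s. and (1) holds a.s. for each $z$. Stochastic integrals are those of Walsh [W]. If (1) holds only for almost every $z$, one modifies $u$ on a null set.

We assume that $a=\sigma\sigma^T$ satisfies

$$\lambda I\le a(w,y)\le\Lambda I,\qquad |a(w,y)-a(w,y')|\le\omega(|y-y'|),\tag{2}$$

where $\lambda>0$ and $\omega$ is continuous, concave and nondecreasing, with $\omega(0)=0$.

Define

$$\mathsf d(z,w)=\|G_z-G_w\|,\qquad V_z(r)=\int_{t(w)>r}G_z(w)G_z(w)^T\,dw .$$

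Our standing assumption on the kernel is:

**(K0)** $V_z(r)$ is invertible for $r<t(z)$, and $\sup_z\operatorname{tr}V_z(t(z)-\delta)\to0$ as $\delta\downarrow0$.

For $t(w)<t(z)$ put

$$\mu_z(w)=\operatorname{tr}\big[G_z(w)^TV_z(t(w))^{-1}G_z(w)\big],$$

and put $\mu_z(w)=0$ otherwise. We also write $\mu_z$ for the measure $\mu_z(w)\,dw$. The condition for Hölder coefficients is:

**(K1)** There is $\kappa$ such that $\mu_z\{w:\mathsf d(z,w)>\rho\}\le\kappa\log(e/\rho)$ for all $z$ and all $0<\rho\le1$.

### Chains

A *chain* is a tuple $\mathbf z=(z_1,\dots,z_n)$ whose times $t_j=t(z_j)$ satisfy $t_1>\dots>t_n$. Let $\Delta_n$ be the set of chains of length $n$, with the product measure. The set $\Delta_0$ consists of the empty chain, and $t_0=T$. An index $j$ is *active* at time $r$ if $t_j>r$.

Let $\Phi(w)$ be the $pn\times m$ matrix obtained by stacking the $G_{z_j}(w)$, and put

$$Q_r=\int_{t(w)>r}\Phi(w)\Phi(w)^Tdw .$$

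The inactive rows and columns of $Q_r$ vanish. The active block is positive definite. Indeed, if a combination of active rows of $\Phi$ vanishes after time $r$, apply (K0) successively on $(t_2\vee r,t_1)$, $(t_3\vee r,t_2)$, and so on. Inverses and determinants always refer to the active block, and an empty determinant equals $1$.

Define the *cost* and the *prediction error* by

$$q(w)=\operatorname{tr}\big[\Phi(w)^TQ_{t(w)}^{-1}\Phi(w)\big],\qquad \varepsilon(w)=\min_{A_j\in\mathbb R^{p\times p}}\Big\|G_w-\sum_{j:\,t_j>t(w)}A_jG_{z_j}\Big\| .$$

Let $A_j(w)$ be the minimizers, and put $\varepsilon_j=\varepsilon(z_j)>0$. The quantities $q(w)$, $\varepsilon(w)$ and $A_j(w)$ depend only on the points active at time $t(w)$. Moreover,

$$\varepsilon(w)\le\|G_w\|,\qquad \varepsilon(w)\le\mathsf d(z_j,w)\quad\text{if }t_j>t(w).\tag{3}$$

The condition for Dini coefficients is:

**(K2)** There is $\kappa$ such that $\int_{\{\varepsilon>\rho\}}q\,dw\le\kappa n\log(e/\rho)$ for all $n$, all chains of length $n$ and all $0<\rho\le1$.

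**Theorem B.** Assume (K0), (2), and one of the following:

* **(H)** Condition (K1) holds and $\omega(r)=Lr^\beta$ for some $\beta\in(0,1]$.
* **(D)** Condition (K2) holds and $\int_0^1\omega(r)\,dr/r<\infty$.

Then:

1. Any two solutions of (1) have the same finite-dimensional distributions.
2. A solution exists if $|b(w,y)|\le b_0(w)$ for some $b_0\in L^2(Z)$.
3. If the hypotheses on $a$ hold only on each ball $\{|y|\le R\}$, with $\lambda,\Lambda,\omega$ depending on $R$, then assertion 1 holds among solutions with $\operatorname{ess\,sup}_Z|u|<\infty$ a.s.

Restricting the kernel to a time window $(s,s']$ leaves $\mu_z$ and $q$ unchanged there, and can only decrease $\mathsf d$ and $\varepsilon$. So (K0), (K1) and (K2) pass to windows with the same $\kappa$. In Sections 3–5 we work on one window, relabelled $(0,T]$, on which

$$\sup_z\|G_z\|\le\varepsilon_*\le1 .$$

By (K0), any prescribed $\varepsilon_*>0$ is achieved on all sufficiently short windows.

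## 3. The cost of steering

Fix a Borel function $\psi\in L^2(Z;\mathbb R^m)$. It will be the argument of a characteristic functional. Let $\mathcal H=\mathbb R\oplus L^2(Z;\mathbb R^m)$. For $f\in\mathcal H$, let $f^{>r}$ be obtained by setting the $L^2$ component to zero at times $\le r$.

Given a chain, let $f_0=(1,\psi)$, and let $f_1,\dots,f_{pn}$ be the rows of $\Phi$, with zero $\mathbb R$-component. Let $\bar\Phi$ be $\Phi$ with the additional zeroth row $\psi^T$. Put

$$\bar Q_r=\big(\langle f_i^{>r},f_k^{>r}\rangle\big)_{i,k}=\mathbf e_0\mathbf e_0^T+\int_{t(w)>r}\bar\Phi\bar\Phi^T\,dw .$$

The index $0$ is always active. For $r=t(w)$ and $1\le l\le m$, define the *controls*

$$h_w^l=\sum_i\big(\bar Q_r^{-1}\bar\Phi(w)\big)_{il}\,f_i^{>r}.$$

They depend only on the points active at time $t(w)$, and they satisfy

$$\langle f_i^{>t},h_w^l\rangle=\bar\Phi_{il}(w)\qquad\text{for all $i$ and all }t\le t(w).\tag{4}$$

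Thus shifting the later noise by $h_w^l$ has the same effect on our observables as a unit impulse at $w$. The total cost is

$$\bar q(w):=\sum_l\|h_w^l\|^2=\operatorname{tr}\big[\bar\Phi(w)^T\bar Q_{t(w)}^{-1}\bar\Phi(w)\big].$$

The formula $v^TQ^{-1}v=\sup_c (c\cdot v)^2/(c^TQc)$ shows that

$$\bar q\ge q\ge\mu_{z_j}\qquad\text{for every }j.\tag{5}$$

Between consecutive chain times, Jacobi's formula gives, for almost every $r$,

$$-\frac d{dr}\log\det Q_r=\int_Sq(r,x)\,dx .\tag{6}$$

The same identity holds for the pairs $(\bar Q,\bar q)$ and $(V_z,\mu_z)$.

The next lemma is a continuous form of familiar facts about recursive least squares; compare [BDE, LW].

**Lemma 1.** For every chain and every $\varphi\in\mathcal H$,

$$\text{(a)}\ \ \int_Z\sum_l\langle\varphi,h_w^l\rangle^2\,dw\le4\|\varphi\|^2,\qquad\qquad \text{(b)}\ \ \int_Z(\bar q-q)\,dw\le\log(1+\|\psi\|^2).$$

*Proof.* (a) Put $v_r=(\langle\varphi,f_i^{>r}\rangle)_i$ and

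$$\mathcal R(r)=\min_c\Big\|\Big(\varphi-\sum_i c_if_i\Big)^{>r}\Big\|^2=\|\varphi^{>r}\|^2-v_r^T\bar Q_r^{-1}v_r .$$

This function is nonincreasing and takes values in $[0,\|\varphi\|^2]$. Between chain times it is locally absolutely continuous, with

$$-\mathcal R'(r)=\int_S\big|\varphi(r,x)-\bar\Phi(r,x)^T\bar Q_r^{-1}v_r\big|^2dx .$$

The vector $\bar\Phi(w)^T\bar Q_r^{-1}v_r$ equals $(\langle\varphi,h_w^l\rangle)_l$. Its distance in $L^2(Z)$ from the $L^2$ component of $\varphi$ is therefore at most $\|\varphi\|$. The triangle inequality gives (a).

(b) By the Schur complement formula,

$$\frac{\det\bar Q_r}{\det Q_r}=1+\min_c\int_{t(w)>r}|\psi-\Phi^Tc|^2dw .$$

This is nonincreasing in $r$ and lies in $[1,1+\|\psi\|^2]$. Now use (6). ∎

**Lemma 2.** For disjoint Borel sets $O_1,\dots,O_n\subset Z$,

$$\int_Z\Big(q-\sum_j1_{O_j}\mu_{z_j}\Big)dw=\log\frac{\det Q_0}{\prod_j\det V_{z_j}(0)}+\sum_j\mu_{z_j}(O_j^c).\tag{7}$$

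The integrand is nonnegative and the logarithm is nonpositive.

*Proof.* The two sign assertions are (5) and the Hadamard–Fischer inequality. Put

$$\Theta(r)=\log\det Q_r-\sum_{j:\,t_j>r}\log\det V_{z_j}(r).$$

We claim that $\Theta$ is continuous at each $t_j$. For $r<t_j$, the rows of $V_{z_j}(r)^{-1/2}G_{z_j}1_{\{t(\cdot)>r\}}$ are orthonormal and supported in $(r,t_j)\times S$. By Cauchy–Schwarz, their inner products with the rows of $G_{z_i}$, $i<j$, tend to zero as $r\uparrow t_j$. Hence $\det Q_r/\det V_{z_j}(r)\to\det Q_{t_j}$. This proves the claim, since right continuity is clear.

Let $Z_\delta$ be $Z$ with the time intervals $(t_j-\delta,t_j]$ removed. By (6), continuity and $\Theta(T)=0$,

$$\int_{Z_\delta}\Big(q-\sum_j\mu_{z_j}\Big)dw\longrightarrow\Theta(0)\qquad(\delta\downarrow0).$$

Add $\sum_j\mu_{z_j}(O_j^c\cap Z_\delta)$ and apply monotone convergence. ∎

By (3) and the nonnegativity of the integrand in (7),

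$$\int_{\{\varepsilon>\rho\}}q\,dw\le\sum_j\mu_{z_j}\{\mathsf d(z_j,\cdot)>\rho\}+\int_Z\Big(q-\sum_j1_{O_j}\mu_{z_j}\Big)dw .\tag{8}$$

**Lemma 3.** Under (K1), for $0<\rho\le1$,

$$\int_{\{\varepsilon>\rho\}}q\,dw\le5\kappa n\log\frac e\rho+2\kappa\sum_{j=1}^n\log\frac1{\varepsilon_j}.$$

*Proof.* Let $\rho_j=1\wedge\min_{i\ne j}\mathsf d(z_i,z_j)>0$. The sets $O_j=\{\mathsf d(z_j,\cdot)\le\rho_j/3\}$ are disjoint. By (7), (8) and (K1), the integral is at most

$$\kappa n\log(e/\rho)+\kappa\sum_j\log(3e/\rho_j).$$

For $0<r\le1$ let $J_r=\{j:\varepsilon_j<2r\}$. By (3), the points with indices outside $J_r$ are at mutual distance at least $2r$. So if $j\notin J_r$ and $\rho_j<r$, then $z_j$ is at distance less than $r$ from a point with index in $J_r$. Different such $j$ give different points. Consequently $\#\{j:\rho_j<r\}\le2\,\#J_r$.

Integrating against $dr/r$ over $(0,1)$ gives $\sum_j\log(1/\rho_j)\le2\sum_j\log(2/\varepsilon_j)$. Since $\log(12e)<4$, the lemma follows. ∎

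## 4. Summing over chains

Let $\xi=(\xi_1+i\xi_2)/\sqrt2$, where $\xi_1,\xi_2$ are independent isonormal Gaussian processes on $\mathcal H$. We take a jointly measurable version. Put

$$|\xi(h_w)|^2=\sum_l|\xi(h_w^l)|^2,\qquad \Pi_{\mathbf z}=\prod_{j=1}^n|\xi(h_{z_j})|^2,\qquad \mathcal M(\mathbf z)=\mathbb E\,\Pi_{\mathbf z}.$$

We use two identities from the Bargmann–Fock space [B]. If $P$ is a holomorphic polynomial, homogeneous of degree $n$, in finitely many coordinates of $\xi$, then

$$\mathbb E\big[|P|^2|\xi(h)|^2\big]=\|h\|^2\,\mathbb E|P|^2+\mathbb E|\partial_hP|^2,\qquad \mathbb E\|\nabla P\|^2=n\,\mathbb E|P|^2.\tag{9}$$

To check them, take $h/\|h\|$ as a coordinate direction. Distinct monomials are orthogonal, and $\mathbb E|\zeta|^{2k}=k!$ for a standard complex Gaussian $\zeta$.

**Proposition 4.** Assume (H) or (D), and let $\theta>0$. If $\varepsilon_*$ is small enough, depending only on $\theta,\kappa,\omega$, then for every $n$ and $\psi$,

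$$\int_{\Delta_n}\mathcal M(\mathbf z)\prod_{j=1}^n\omega(\varepsilon_j)\,d\mathbf z\le(1+\|\psi\|^2)\,(e/\theta)^n .$$

*Proof.* Put $\varpi(r)=Lr^{\beta/2}$ in case (H), and $\varpi=\omega$ in case (D). Define

$$\ell(w)=\varpi(\varepsilon(w))\,|\xi(h_w)|^2,\qquad I_{\mathbf z}=\int_Z\ell(w)\,dw .$$

*Step 1: a point-process bound.* For fixed $\xi$,

$$\int_{\Delta_n}e^{-\theta I_{\mathbf z}}\prod_{j=1}^n\theta\ell(z_j)\,d\mathbf z\le1.\tag{10}$$

Indeed, on the slab $t_j\le t(w)<t_{j-1}$, the function $\ell$ is determined by $z_1,\dots,z_{j-1}$. Bound $I_{\mathbf z}$ from below by the sum of the integrals over these slabs. Then integrate over $z_n,z_{n-1},\dots,z_1$, in that order. Each integral has the form

$$\int_0^{t_{j-1}}k(r)\exp\Big(-\int_r^{t_{j-1}}k\Big)dr$$

with $k\ge0$, so it is at most $1$.

*Step 2: the tilted mean of $I_{\mathbf z}$.* The variable $\Pi_{\mathbf z}$ is a sum of terms $|P|^2$ with $P=\prod_j\xi(h_{z_j}^{l_j})$. Apply (9) to each term, and apply Lemma 1(a) to the real and imaginary parts of $\nabla P$. This gives

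$$\mathbb E[\Pi_{\mathbf z}I_{\mathbf z}]\le\mathcal M(\mathbf z)J(\mathbf z),\qquad J(\mathbf z):=\int_Z\varpi(\varepsilon)\,\bar q\,dw+4n\varpi(\varepsilon_*).$$

When $\mathcal M(\mathbf z)>0$, Jensen's inequality for the probability with density $\Pi_{\mathbf z}/\mathcal M(\mathbf z)$ gives

$$\mathbb E[\Pi_{\mathbf z}e^{-\theta I_{\mathbf z}}]\ge\mathcal M(\mathbf z)e^{-\theta J(\mathbf z)}.$$

Taking expectations in (10), we obtain

$$\int_{\Delta_n}\mathcal M(\mathbf z)\,e^{-\theta J(\mathbf z)}\prod_j\varpi(\varepsilon_j)\,d\mathbf z\le\theta^{-n}.\tag{11}$$

*Step 3: the size of $J$.* Let $D=\int_0^{\varepsilon_*}\log(e/\rho)\,d\varpi(\rho)$. Then $\varpi(\varepsilon_*)\le D$. Also $D\to0$ as $\varepsilon_*\to0$, because $\int_0^1\varpi(\rho)\,d\rho/\rho<\infty$. Write

$$\int_Z\varpi(\varepsilon)\,q\,dw=\int_0^{\varepsilon_*}\Big(\int_{\{\varepsilon>\rho\}}q\,dw\Big)d\varpi(\rho).$$

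Using Lemma 1(b), together with Lemma 3 or (K2), we find

$$J\le D\log(1+\|\psi\|^2)+(5\kappa+4)Dn+2\kappa D\sum_j\log\frac1{\varepsilon_j}.$$

In case (D) the last term is absent.

Choose $\varepsilon_*$ so that $\theta(5\kappa+4)D\le1$. In case (H), require also $2\kappa\theta D\le\beta/2$. In both cases,

$$e^{-\theta J}\prod_j\varpi(\varepsilon_j)\ge(1+\|\psi\|^2)^{-1}e^{-n}\prod_j\omega(\varepsilon_j).$$

Substitution in (11) completes the proof. ∎

## 5. The parametrix

In this section $M(dw)=\varsigma(w)W(dw)$, where $\varsigma$ is progressively measurable and

$$\varsigma(w)\varsigma(w)^T=a(w,v(w)),\qquad v(z)=\int_Z G_z\,dM .$$

The function $a$ may depend measurably on an $\mathcal F_0$-measurable parameter, provided (2) holds for every value of that parameter.

Fix a chain of length $n$. For $y=(y_0,y_1,\dots,y_n)\in\mathbb R\times(\mathbb R^p)^n$, define the prediction and the frozen covariance

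$$\hat y(w)=\sum_{j:\,t_j>t(w)}A_j(w)y_j,\qquad C_t(y)=\lambda\,\mathbf e_0\mathbf e_0^T+\int_{t(w)>t}\bar\Phi(w)\,a(w,\hat y(w))\,\bar\Phi(w)^Tdw .$$

Then $\lambda\bar Q_t\le C_t(y)\le\Lambda\bar Q_t$.

Let $\gamma_C$ denote the centred Gaussian density with covariance $C$. On functions of $\eta\in\mathbb R^{1+pn}$, put $\nabla_w=\bar\Phi(w)^T\nabla_\eta$ and $B:\nabla_w^2=\sum_{l,l'}B_{ll'}\nabla_w^l\nabla_w^{l'}$. Define

$$B_j(y)=a(z_j,y_j)-a(z_j,\hat y(z_j)),\qquad \mathcal L_y=\prod_{j=1}^n\tfrac12B_j(y):\nabla_{z_j}^2 .$$

For fixed $y$, this operator has constant coefficients in $\eta$. For $0\le t<t_n$, let

$$F_{\mathbf z}(t,\eta)=\int e^{iy_0}\,\big(\mathcal L_y\gamma_{C_t(y)}\big)(\eta-y)\,dy .$$

We evaluate this function along the martingale $\eta(t)=\int_{t(w)\le t}\bar\Phi\,dM$. Its $j$th block satisfies $\eta_j(t_j)=v(z_j)$.

**Lemma 5.** There is $C_0=C_0(p,m,\lambda,\Lambda)$ such that, for $0\le t<t_n$,

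$$\mathbb E\,|F_{\mathbf z}(t,\eta(t))|\le C_0^{\,n+1}\,\mathcal M(\mathbf z)\prod_j\omega(\varepsilon_j).$$

*Proof. Step 1: moving the derivatives onto the noise.* Fix $y$, put $C=C_t(y)$, and let $x\in\mathbb R^{1+pn}$. The span of the $f_i^{>t}$ and the $h_{z_j}^l$ has dimension $N\le1+(p+m)n$. Regard the restriction of $\xi$ to this span as a standard Gaussian vector in $\mathbb C^N$. Consider the entire function

$$\Psi(\xi)=\gamma_C(x+\zeta),\qquad \zeta=\sqrt\lambda\,\big(\xi(f_i^{>t})\big)_i .$$

Write $|x|_{C^{-1}}^2=x^*C^{-1}x$. Since $\bar Q_t$ is the Gram matrix of the $f_i^{>t}$, we have $|\zeta|_{C^{-1}}^2\le\lambda^{-1}|\zeta|^2_{\bar Q_t^{-1}}\le|\xi|^2$. Also,

$$-\tfrac12|x+\operatorname{Re}\zeta|^2_{C^{-1}}+\tfrac12|\operatorname{Im}\zeta|^2_{C^{-1}}\le-\tfrac14|x|^2_{C^{-1}}+\tfrac12|\zeta|^2_{C^{-1}}.$$

Therefore

$$|\Psi(\xi)|\le(2\Lambda/\lambda)^{(1+pn)/2}\,\gamma_{2\Lambda\bar Q_t}(x)\,e^{|\xi|^2/2}.$$

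For an entire function with this growth,

$$\partial_{h_1}\cdots\partial_{h_k}\Psi(0)=\mathbb E\Big[\Psi(\xi)\prod_{i=1}^k\overline{\xi(h_i)}\Big].$$

Indeed, averaging over the rotations $\xi\mapsto e^{is}\xi$ leaves only the Taylor term of degree $k$. For that term the formula is Gaussian integration by parts.

By (4), differentiating $\Psi$ in the direction $h_{z_j}^l$ amounts to applying $\sqrt\lambda\,\nabla_{z_j}^l$ to $\gamma_C$. Moreover, scaling $\xi$ by $\sqrt2$ shows that $\mathbb E[e^{|\xi|^2/2}\Pi_{\mathbf z}]=2^{N+n}\mathcal M(\mathbf z)$. Hence

$$|\mathcal L_y\gamma_{C_t(y)}(x)|\le C_1^{\,n+1}\mathcal M(\mathbf z)\,\gamma_{2\Lambda\bar Q_t}(x)\prod_j|B_j(y)|,\tag{12}$$

with $C_1=C_1(p,m,\lambda,\Lambda)$.

*Step 2: the prediction errors.* Let $\tilde M$ equal $M$ up to time $t$, and equal $\sqrt{2\Lambda}$ times an independent white noise afterwards. Let $Y$ be $\int\bar\Phi\,d\tilde M$ with an independent $\mathcal N(0,2\Lambda)$ variable added to its zeroth coordinate. Given $\mathcal F_t$, the density of $Y$ is $\gamma_{2\Lambda\bar Q_t}(\eta(t)-y)$. By (12), it remains to bound $\mathbb E\prod_j|B_j(Y)|$.

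We have

$$E_j:=Y_j-\hat Y(z_j)=\int e_j\,d\tilde M,\qquad e_j=G_{z_j}-\sum_{i<j}A_i(z_j)G_{z_i}.$$

The $e_j$ are Gram–Schmidt residuals. So $\|e_j\|=\varepsilon_j$, and the rows of $e_j$ are orthogonal to those of $e_i$ for $i\ne j$. For any sign vectors $s_j\in\{\pm1\}^p$, it follows that

$$\Big\|\sum_je_j^Ts_j/\varepsilon_j\Big\|^2\le pn .$$

The covariance density of $\tilde M$ is at most $2\Lambda I$. The exponential supermartingale therefore gives $\mathbb E\exp(\sum_js_j\cdot E_j/\varepsilon_j)\le e^{\Lambda pn}$. Summing over the signs,

$$\mathbb E\exp\Big(\sum_j|E_j|/\varepsilon_j\Big)\le2^{pn}e^{\Lambda pn}.$$

Finally, concavity gives $|B_j(Y)|\le\omega(|E_j|)\le\omega(\varepsilon_j)e^{|E_j|/\varepsilon_j}$. ∎

For $t(w)=r<t_n$, define the remainder attached to the longer chain $(\mathbf z,w)$ by

$$R_{(\mathbf z,w)}=\int e^{iy_0}\,\tfrac12\big[a(w,v(w))-a(w,\hat y(w))\big]:\big(\nabla_w^2\mathcal L_y\gamma_{C_r(y)}\big)(\eta(r)-y)\,dy .$$

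All objects on the right belong to the chain $\mathbf z$. Put also $R_\emptyset=e^{-\lambda/2}e^{iM(\psi)}$, where $M(\psi)=\int\psi\cdot dM$.

**Lemma 6.** As $t\uparrow t_n$, we have $F_{\mathbf z}(t,\eta(t))\to R_{\mathbf z}$ a.s. and in $L^1$.

*Proof.* For the empty chain, $F_\emptyset(t,\eta)=e^{i\eta-C_t/2}$ and $C_t\to\lambda$.

Let $n\ge1$, and use primes for objects attached to $(z_1,\dots,z_{n-1})$. Put $V=V_{z_n}(t)$ and substitute $y_n=\eta_n(t)-V^{1/2}x$. The operator $\mathcal L_y$ does not differentiate in $\eta_n$, because $G(z_n,z_j)=0$ for $j\le n$. Hence

$$F_{\mathbf z}(t,\eta(t))=\iint e^{iy_0}\big(\mathcal L_y\gamma_{\tilde C}\big)(\eta'(t)-y',x)\,dx\,dy',$$

where $\tilde C$ is $C_t(y)$ multiplied on both sides by $\operatorname{diag}(I,V^{-1/2})$.

As in Lemma 2, the same rescaling of $\bar Q_t$ converges to $\operatorname{diag}(\bar Q'_{t_n},I)$. So $\tilde C$ stays in a fixed compact set of positive definite matrices. The integrand is thus bounded by $C\exp(-c|\eta'(t)-y'|^2-c|x|^2)$, with deterministic constants depending on the chain. In particular, $F_{\mathbf z}(t,\eta(t))$ is bounded.

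Fix $(y',x)$ and let $t\uparrow t_n$. The upper left block of $\tilde C$ tends to $C'_{t_n}(y')$, and the off-diagonal blocks tend to zero. Let $\Sigma_t(y')$ be the value of the lower right block at $x=0$. The lower right block differs from $\Sigma_t(y')$ by at most

$$p\,\omega\big(\sup_w|A_n(w)|\cdot|V^{1/2}x|\big)\longrightarrow0 .$$

Here $\sup_w|A_n(w)|<\infty$, because $\|G_w\|\le1$ and $Q_0$ is invertible. Finally, $y_n\to v(z_n)$.

By dominated convergence, we may replace $\gamma_{\tilde C}$ by $\gamma_{C'_{t_n}(y')}\otimes\gamma_{\Sigma_t(y')}$, $\eta'(t)$ by $\eta'(t_n)$, and $y_n$ by $v(z_n)$, with an error tending to zero. The integral over $x$ is then $1$, and what remains is $R_{\mathbf z}$. ∎

**Proposition 7.** Take $\varepsilon_*$ from Proposition 4 with $\theta=2eC_0$. Then for every $\psi$,

$$\mathbb E\big[e^{iM(\psi)}\mid\mathcal F_0\big]=e^{\lambda/2}\sum_{n\ge0}\int_{\Delta_n}F_{\mathbf z}(0,0)\,d\mathbf z .\tag{13}$$

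*Proof.* Lemmas 5 and 6 and Proposition 4 give

$$\int_{\Delta_n}\mathbb E|F_{\mathbf z}(0,0)|\,d\mathbf z+\int_{\Delta_n}\mathbb E|R_{\mathbf z}|\,d\mathbf z\le2C_0(1+\|\psi\|^2)\,2^{-n}.\tag{14}$$

Fix $t<t_n$. For $r\le t$, the matrices $C_r(y)$ stay in a compact set of positive definite matrices. Hence $F_{\mathbf z}$ has bounded $\eta$-derivatives of all orders. These are absolutely continuous in $r$, with time derivatives bounded by a constant times $\int_S|\bar\Phi(r,x)|^2dx$. So Itô's formula applies on $[0,t]$.

With $w=(r,x)$, we have

$$\partial_r\gamma_{C_r(y)}=-\tfrac12\int_Sa(w,\hat y(w)):\nabla_w^2\gamma_{C_r(y)}\,dx,\qquad \frac{d\langle\eta\rangle_r}{dr}=\int_S\bar\Phi(w)\,a(w,v(w))\,\bar\Phi(w)^Tdx .$$

The drift of $F_{\mathbf z}(r,\eta(r))$ is therefore $\int_SR_{(\mathbf z,w)}\,dx$.

Multiply by a bounded $\mathcal F_0$-measurable variable $\Xi$, take expectations, and let $t\uparrow t_n$. By Lemma 6 and (14), for almost every chain,

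$$\mathbb E[\Xi R_{\mathbf z}]=\mathbb E[\Xi F_{\mathbf z}(0,0)]+\int_{t(w)<t_n}\mathbb E[\Xi R_{(\mathbf z,w)}]\,dw .$$

Iterate this identity, starting from the empty chain. The remainder tends to zero by (14). ∎

The right side of (13) depends only on $G$, $a$ and $\psi$. The admissible window length does not depend on $\psi$.

## 6. Proof of Theorem B

### A canonical representation

Let $(\varphi_l)$ be an orthonormal basis of $L^2(S;\mathbb R^m)$. For a solution of (1), define

$$X_t^l=\int_{(0,t]\times S}\varphi_l\cdot\big[b\,dw+\sigma\,W(dw)\big].$$

The process $X=(X^l)_l$ takes values in a countable product of copies of $C([0,T])$.

Call a function *elementary* if it is a finite rational combination of functions $1_{(r,r']}\varphi_l$ with $r,r'$ rational. For elementary $f$, linearity defines a continuous functional $X(f)$ of the path. Enumerate the elementary functions. For each row of $G_z1_{\{t(\cdot)\le s\}}$, choose the first elementary function that vanishes after time $s\wedge t(z)$ and lies within $2^{-k}$ of that row. Call the resulting matrix $G^{[k]}_{z,s}$, and put

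$$U_s(z,X)=g(z)+\lim_kX\big(G^{[k]}_{z,s}\big),\qquad U=U_T.$$

The limit is taken to be $0$ where it does not exist. The function $U_s$ is jointly Borel and depends only on $X$ up to time $s\wedge t(z)$. It does not depend on the solution. By the Itô isometry and Borel–Cantelli, $U_s(z,X)$ is a.s. the right side of (1) with the integral stopped at time $s$. In particular $u(z)=U(z,X)$ a.s. So it suffices to determine the law of $X$.

### Uniqueness for $b=0$

Partition $(0,T]$ into windows short enough for Proposition 7. On a window $(s,s']$, write $u=U_s(\cdot,X)+v$. Apply the proposition with the coefficient $a(w,U_s(w,X)+y)$.

Formula (13) gives the conditional characteristic functional of the increments of $X$ on this window. It is a Borel function of $X|_{[0,s]}$, and it is the same function for every solution. Induction over the windows determines the law of $X$.

### Existence and a comparison principle

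Suppose that $X$ solves the drift-free equation up to a stopping time $\tau\le T$. This means that it is generated by $\sigma(w,U(w,X))W(dw)$ on $[0,\tau]$. We allow $\tau=0$. Define $X^{(k)}=X$ up to time $\tau$, and continue it with the coefficient

$$\sigma\big(w,U_{(t(w)-1/k)^+}(w,X^{(k)})\big).$$

This is an explicit recursion on intervals of length $1/k$. Each coordinate is a martingale with bracket density at most $\Lambda$, so the laws are tight.

For each $w$, the difference $U_{(t(w)-1/k)^+}(w,X^{(k)})-U(w,X^{(k)})$ tends to zero in $L^2$. Also, $U(w,\cdot)$ is approximated in $L^2$ by the continuous functionals $g(w)+X(G^{[j]}_{w,T})$. This approximation is uniform over the laws of the $X^{(k)}$ and, by Fatou's lemma, over their limit points. Since $a$ is bounded and continuous in $y$, the martingale identities pass to the limit. Under any limit law, the $X^l$ are martingales with

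$$\langle X^l,X^{l'}\rangle_t=\int_{t(w)\le t}\varphi_l^T\,a(w,U(w,X))\,\varphi_{l'}\,dw .$$

By Lévy's theorem, $\sigma^{-1}dX$ is a white noise, and $U(\cdot,X)$ solves (1) with $b=0$. Taking $\tau=0$ proves existence. Call the unique law $P^0$.

For general $\tau$, we have $X^{(k)}=X$ on $\{\tau=T\}$. Passing to the limit gives the inequality of measures

$$\mathbb P(X\in\cdot\,,\ \tau=T)\le P^0.\tag{15}$$

### Drift

Evaluate $a$ and $b$ at $(w,U(w,X))$. Under $P^0$, define

$$\mathcal E=\exp\Big(\int_Za^{-1}b\cdot dX-\tfrac12\int_Zb\cdot a^{-1}b\,dw\Big)$$

when the second integral is finite, and $\mathcal E=0$ otherwise. Fatou's lemma gives $\int\mathcal E\,dP^0\le1$.

Given a solution of (1), let $\tau_k$ be the first time the running integral of $b\cdot a^{-1}b$ reaches $k$, or $T$ if it never does. Girsanov's theorem gives an equivalent probability $\mathbb P_k$ under which the drift vanishes up to $\tau_k$.

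On $\{\tau_k=T\}$ we have $d\mathbb P/d\mathbb P_k=\mathcal E(X)$. Here the stopped stochastic integral has a common version under $P^0$ and the $\mathbb P_k$-law of $X$. One obtains it by approximating the integrand by simple processes under the sum of these two laws.

Apply (15) to $\mathbb P_k$ and let $k\to\infty$. This gives $\operatorname{Law}(X)\le\mathcal EP^0$. The left side has mass $1$ and the right side has mass at most $1$, so they are equal. This proves assertion 1. Assertion 2 follows from Novikov's criterion and Girsanov's theorem applied to $P^0$.

### Localization

Let $\sigma_R$ be $\sigma$ composed with the projection onto $\{|y|\le R\}$. Let $P_R^0$ and $\mathcal E_R$ be the corresponding objects, and put

$$\Omega_R=\{\operatorname{ess\,sup}_Z|U(\cdot,X)|\le R\}.$$

Repeat the preceding argument, stopping also when the running essential supremum exceeds $R$. For any solution as in assertion 3, this gives

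$$1_{\Omega_R}\operatorname{Law}(X)\le\nu_R:=1_{\Omega_R}\mathcal E_RP_R^0 .$$

For $R'>R$, (15) gives $1_{\Omega_R}P_R^0\le P_{R'}^0$, and the two exponentials agree on $\Omega_R$. So the $\nu_R$ increase to a measure of mass at most $1$. This measure dominates $\operatorname{Law}(X)$ and hence equals it. Assertion 3 follows. ∎

## 7. Proof of Theorem A

All kernels in Theorem A are diagonal. The functions $\mu_z$, $q$ and $\mathsf d^2$ are sums of their scalar counterparts. A modulus of continuity on $\mathbb R^m$ has a concave majorant at most twice as large, so (2) holds with a Hölder or Dini $\omega$. Condition (K0) is immediate from the explicit kernels.

For (K1), it suffices to show that each scalar entry satisfies

$$\mathsf d(z,w)\le C|z-w|^\gamma,\qquad \mu_z\{w:|z-w|>\rho\}\le C\log(e/\rho)\tag{16}$$

for some $\gamma>0$. Below, $z=(t,x)$ and $w=(t-\tau,x')$.

### Wave equation

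On the line, $G=\frac12 1_{\{|x-x'|<\tau\}}$. On the other domains, $G$ is a signed sum of boundedly many images of this function. Hence $\mathsf d(z,w)^2\le C|z-w|$. Also $|z-w|\le2\tau$ on the support of $G_z$.

Let $\delta(x)=\min(x,1-x)$ in the Dirichlet case, and $\delta(x)=1$ otherwise. Then

$$\int_SG^2dx'\le C\delta(x)\quad(\tau\le T),\qquad \int_SG^2dx'\ge c\,\tau\,\delta(x)\quad(\tau\le1/4).$$

Only the Dirichlet case needs comment. Suppose $x\le1/2$. The upper bound follows by pairing the images $2k\pm x$. For the lower bound, $G=1/2$ on $(|x-\tau|,x+\tau)$, an interval of length $2\min(x,\tau)$.

By (6), for $\tau_0<t$,

$$\mu_z\{\tau>\tau_0\}=\log\frac{V_z(0)}{V_z(t-\tau_0)}\le\log\frac C{(\tau_0\wedge1)^2}.$$

For $\tau_0\ge t$ the set is empty. This proves (16).

### Fractional heat and fractional Volterra kernels

These kernels have the form $G=\tau^s\phi((x-x')/\tau^\chi)$ on $\mathbb R^d$, with $\chi>0$ and $2H:=2s+\chi d+1>0$.

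For the Volterra kernel, $d=0$, and the first bound in (16) holds for any $\gamma<\min(H,1)$.

For the fractional heat kernel, $\chi=1/(2\alpha)$, $2H=1-d/(2\alpha)$ and $\hat\phi(k)=e^{-|k|^{2\alpha}}$. Plancherel's theorem gives

$$\mathsf d(z,w)^2\le C\int_{\mathbb R^d}\frac{1\wedge\big(|k|^2|x-x'|^2+\tau|k|^{2\alpha}\big)}{1+|k|^{2\alpha}}\,dk .$$

Since $2\alpha>d$, this yields the first bound in (16). Also $\nabla\hat\phi\in L^2$, so $\int|y|^2\phi(y)^2dy<\infty$.

In both cases $V_z(t-\tau)=c\,\tau^{2H}$. Thus $\mu_z$ is the image of

$$2H\,\frac{d\tau}\tau\otimes\frac{\phi(y)^2dy}{\|\phi\|^2},\qquad 0<\tau<t,$$

under $(\tau,y)\mapsto(t-\tau,x-\tau^\chi y)$. The condition $|z-w|>\rho$ forces

$$\tau\ge c\Big(\frac{\rho}{1+|y|}\Big)^{\max(1,1/\chi)}.$$

Integrating first in $\tau$ and then in $y$ proves the second bound in (16). This completes part 1.

### Heat equation

We verify (K2). Let $\varrho(z,w)=\max(|\tau|^{1/2},|x-x'|)$ be the parabolic distance. The standard heat-kernel increment bound is $\mathsf d\le C\varrho^{1/2}$ on each of the listed domains. Given a chain, let $\varrho(w)$ be the distance from $w$ to the points active at time $t(w)$. If there are none, then $q(w)=0$.

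The scalar cost $q(w)$ is the supremum of

$$f(w)^2\Big/\int_{t(\cdot)>t(w)}f^2$$

over nonzero combinations $f$ of the active $G_{z_j}$. Extend $f$ to the whole line by periodicity or reflection, and by zero to later times. It solves the backward heat equation away from the active points and their images.

With $r=t(w)$ and $\varrho=\varrho(w)$, the interior $L^2$–$L^\infty$ estimate gives

$$f(w)^2\le C\varrho^{-3}\int_r^{r+\varrho^2/4}\int_{x'-\varrho/2}^{x'+\varrho/2}f^2 .$$

If $S$ is bounded, then $\varrho$ is bounded, and this cylinder covers $S$ a bounded number of times. Hence $q(w)\le C\varrho(w)^{-3}$ in all cases.

By (3), $\varepsilon(w)>\rho$ implies $\varrho(w)>c\rho^2$. Therefore

$$\int_{\{\varepsilon>\rho\}}q\,dw\le C\sum_j\int_{\{\varrho(z_j,w)>c\rho^2\}}\varrho(z_j,w)^{-3}dw\le Cn\log(e/\rho).$$

On the line, the integral converges at spatial infinity because $T<\infty$.

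### Monotone Volterra kernels

It suffices to verify (K2) for $m=1$. Passing to $K I_m$ multiplies $q$ by $m$ and $\varepsilon$ by $\sqrt m$.

Put $\mathcal V(\tau)=\int_0^\tau K^2$. Monotonicity gives $(K(s)-K(s+\tau))^2\le K(s)^2-K(s+\tau)^2$. Hence

$$\mathsf d(t,t-\tau)^2\le2\mathcal V(\tau).$$

In the variable $\tau$, the measure $\mu_t$ is $d\log\mathcal V(\tau)$. It follows that

$$\mu_t\{\mathsf d(t,\cdot)>\rho\}\le\log^+\big(2\mathcal V(T)/\rho^2\big).$$

Apply Lemma 2 with $O_j=(t_{j+1},t_j)$ and $t_{n+1}=0$. The right side of (7) equals

$$\log\det Q_0-\sum_j\log\mathcal V(t_j-t_{j+1}).$$

Now $\det Q_0$ is also the Gram determinant of the differences $G_{t_j}-G_{t_{j+1}}$, where $G_0=0$. By Hadamard's inequality, the last display is at most $n\log2$. Inequality (8) now gives (K2). This completes part 2. ∎

**Scope.** The results concern uniqueness in law for white noise. We make no claim about pathwise uniqueness, spatially coloured noise, or coefficients that are continuous but not Dini.
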